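\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}
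\numberwithin{equation}{section}

\begin{document}
\title[Structural stability]{$C^1$ structural stability of abelian horospherical actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By theorems of Ma\~n\'e and Hayashi, $C^1$ structural stability of a
diffeomorphism or a flow forces hyperbolicity. We show that this is false for
actions of $\RR^k$, for every $k\geq3$. Apart from an explicit projective family,
the action of an abelian horospherical subgroup on a compact quotient of a simple
Lie group is $C^1$ structurally stable. All nearby actions are minimal and uniquely
ergodic, and their derivatives grow polynomially.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Horospherical actions}
Let $G$ be a connected noncompact simple real Lie group with finite center, let
$\Gamma$ be a cocompact lattice in $G$, and let $M=\Gamma\backslash G$. A subgroup
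$N$ of $G$ is \emph{horospherical} if it is the unipotent radical of a proper
parabolic subgroup. We always assume that $N$ is abelian. Its Lie algebra
$\fn\cong\RR^k$ then acts on $M$ by
\[
 \alpha^z(x)=x\exp(z),\qquad z\in\fn .
\]
This action is free, minimal and uniquely ergodic \cite{Ve}. It has no hyperbolicity
at all, since $\norm{D\alpha^z}$ grows quadratically in $|z|$.

We say that $N$ is \emph{of projective type} if
$\fg=\mathrm{Lie}(G)$ is $\mathfrak{sl}(m+1,\KK)$, where $\KK=\RR$ or $\CC$ and
$m\geq1$, and the parabolic subgroup is the stabilizer of a line or a hyperplane in
$\KK^{m+1}$. The horocycle flow is the case $\KK=\RR$, $m=1$.

\subsection{Structural stability and related notions}
A \emph{$C^1$ action} $\beta$ of $\RR^k$ is given by $k$ vector fields of class
$C^1$ whose flows commute. As for flows, actions are topologized by the $C^1$
distance between their generators. We view the elements of $\fg$ as vector fields
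on $M$, and write the generators of an action $\beta$ of $\fn$ on $M$ as
\[
 \tilde X=X+pX,\quad X\in\fn,\qquad\text{where } p:M\to\mathrm{Hom}(\fn,\fg).
\]
We call $\beta$ an \emph{$\eps$-perturbation} of $\alpha$ if
$\norm{p}_{C^1}\leq\eps$. It is not assumed to preserve a volume.

An \emph{orbit equivalence} between two actions is a homeomorphism that takes the
orbits of the first onto the orbits of the second. An action is \emph{$C^1$
structurally stable} if it is orbit equivalent to every action in some $C^1$
neighborhood.

\subsection{History and motivation}
Palis and Smale conjectured that structurally stable systems are hyperbolic
\cite{PaS}. In the $C^1$ topology this was proved by Ma\~n\'e for diffeomorphisms
\cite{Man} and by Hayashi for flows \cite{Hay}. Smale proposed to extend the
theory to actions of Lie groups \cite{Sm}, and sufficient conditions for stability
were found soon afterwards. They include Camacho's Morse--Smale actions of $\RR^2$
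\cite{Cam}, Anosov actions \cite{HPS} and, for $\Omega$-stability, the Axiom A
actions of Pugh and Shub \cite{PuS}. Each of these conditions is a form of
hyperbolicity. As far as we know, the converse has remained open.

\smallskip
$(Q_1)$ Let $k\geq2$. Must a $C^1$ structurally stable $\RR^k$ action, with orbits
of positive codimension, have a nonzero Lyapunov exponent?
\smallskip

There is a positive result of this kind in low dimension. Maquera and Tahzibi
showed that a robustly transitive $\RR^2$ action on a closed orientable
$3$-manifold, with a dense orbit that is not a plane, is defined by an Anosov flow
\cite{MT}.

Evidence in the other direction comes from smooth rigidity theory. For Anosov
actions of higher rank this theory goes back to Katok and Spatzier \cite{KS}. For
parabolic actions, rigidity within families was proved by Damjanovi\'c and Katok
\cite{DK} and by Damjanovi\'c and Tanis \cite{DT}. The work closest to ours is that
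of Z.~J.~Wang \cite{Wa}. One of her results concerns abelian subgroups of maximal
dimension in $SL(n,\RR)$, $n\geq6$, which are horospherical. It says that for some
large $\ell$, every $C^\infty$ action that is $C^\ell$ close to $\alpha$ is
smoothly conjugate to $\alpha$, up to an automorphism of $\RR^k$. So these actions
are stable in a topology of high order. The proof is a KAM iteration, which loses
derivatives and does not reach the $C^1$ topology of the stability conjecture. It
also requires $G$ to have higher rank.

\smallskip
$(Q_2)$ Which abelian horospherical actions are $C^1$ structurally stable?

\subsection{Results of the paper}
Our first theorem answers $(Q_2)$. The answer does not depend on $\Gamma$, and it
covers groups of real rank one.

\begin{theorem}\label{th:class}
The action $\alpha$ is $C^1$ structurally stable if and only if $N$ is not of
projective type.
\end{theorem}

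The main part is the following quantitative statement.

\begin{theorem}\label{th:main}
Suppose that $N$ is not of projective type. There are $\eps_0,C>0$ such that for
$0<\eps\leq\eps_0$, every $\eps$-perturbation $\beta$ of $\alpha$ admits an orbit
equivalence $h$ with $\alpha$ satisfying
\[
 \sup_{x\in M}d(h(x),x)\leq C\eps\log(1/\eps).
\]
\end{theorem}

The parabolic behavior of $\alpha$ persists as well.

\begin{corollary}\label{co:dyn}
Every action $\beta$ as in Theorem \ref{th:main} is free, minimal and uniquely
ergodic, and $\norm{D\beta^z}=O(|z|^4)$ as $|z|\to\infty$. In particular, every
element of $\beta$ has zero topological entropy and only zero Lyapunov exponents.
\end{corollary}

The next corollary answers $(Q_1)$ negatively for all $k\geq3$.

\begin{corollary}\label{co:k}
For every $k\geq3$, the frame bundle of any closed oriented hyperbolic manifold of
dimension $k+1$ carries a nonempty $C^1$ open set of structurally stable $\RR^k$
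actions, all of which are free and minimal and have only zero Lyapunov exponents.
\end{corollary}

We do not settle $(Q_1)$ for $k=2$, because the two-dimensional examples of our
family are of projective type. Also, we do not claim that $h$ is a conjugacy or that
it is smooth. Thus for smooth and $C^\ell$ small perturbations of the actions
treated in \cite{Wa}, the conclusion there is stronger than ours.

\section{Proof strategy}

There is an element $a\in G$ such that right translation by $a$ conjugates
$\alpha^{\Lambda z}$ to $\alpha^z$, where $\Lambda>1$ is large. We construct
diffeomorphisms $\Theta_j$ that play the role of $a^j$ for the perturbed action, and
we study the renormalized actions
\[
 \beta_j^z=\Theta_j\circ\beta^{\Lambda^jz}\circ\Theta_j^{-1}.
\]
Conjugating by $a^j$ itself would multiply the size of the perturbation by a power
of $\Lambda^j$. The proof has to show first that this growth can be avoided, and then
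that there is decay.

\subsection{Boundedness of the renormalized actions}
We project an orbit of $\beta$ to the flag manifold of $G$. The result is an almost
conformal map, for the conformal structure that $G$ preserves. Unless $N$ is of
projective type, this structure satisfies a Liouville theorem and hence a Korn
inequality. We let $\Theta_j(g)$ be the element of $G$ that best approximates the
projected orbit of $g$ at scale $\Lambda^j$. Korn's inequality is invariant under
scaling, so it gives bounds that are uniform in $j$: every $\beta_j$ is a
$C\eps$-perturbation of $\alpha$ (Proposition \ref{pr:frame}). The use of Korn's
inequality to compare almost conformal maps with M\"obius maps is taken from
Reshetnyak's stability theory \cite{Re}.

\subsection{Convergence in the iteration}
Each step corrects $a$ by an element $\vartheta_j$ of size $O(\eps)$, and these
corrections must be summable. We show that averaging along orbits, followed by
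renormalization, is a strong contraction of the Sobolev space $W^{1,2}(M)$ modulo
constants (Proposition \ref{pr:avg}). No derivative is lost, so the estimate survives
$C^1$ perturbations. It yields equidistribution of the perturbed orbits at a
polynomial rate. A homogenization argument then shows that $\vartheta_j$ tends to the
identity exponentially fast (Proposition \ref{pr:iter}).

The combination of averaging and renormalization goes back to Marcus \cite{Mar}. For
$\beta=\alpha$ our averages are the directional smoothing operators of
\cite[Section 8]{Wa}, and formula \eqref{eq:comm} below is a perturbed form of the
commutation rule proved there. We combine it with the div--curl identity \cite{Mu},
in the spirit of the commutator arguments for mixing in \cite{Ku,Ti}.

\subsection{Construction of the orbit equivalence}
We define $h(g)$ so that the sequence $h(g)a^j$ shadows $\Theta_j(g)$ with an
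exponentially small error. Under renormalization, distinct orbits can approach each
other only at a rate close to $1$. Hence they cannot have the same image under $h$.

\section{Notations and preparatory steps}

\subsection{Notation throughout this paper}\label{se:not}
\begin{enumerate}
\item The letter $C$ and the symbol $O(\cdot)$ refer to constants determined by $G$,
$\Gamma$, $N$ and the choices fixed in this subsection. Further dependence is shown
by subscripts. The number $\eps$ is always assumed to be small enough.

\item Since $N$ is abelian, there is $H_0\in\fg$ such that
$\fg=\fn\oplus\fl\oplus\fu$ is the decomposition into eigenspaces of $\ad H_0$, with
eigenvalues $1,0,-1$. We put $\fq=\fl\oplus\fu$ and write $V_\fn,V_\fl,V_\fu,V_\fq$
for the components of $V\in\fg$. We fix an inner product for which the three
eigenspaces are orthogonal. For $\Lambda\geq2$ let $a=\exp((\log\Lambda)H_0)$. Then
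$\Ad(a)$ acts on $\fn,\fl,\fu$ by $\Lambda,1,\Lambda^{-1}$.

\item The tangent spaces of $G$ and $M$ are identified with $\fg$ by left
translation, and $d$ is the left invariant distance. Norms of functions on $M$ refer
to the Haar probability measure. Actions on $M$ are lifted to $G$, where they commute
with $\Gamma$. By Gronwall's inequality, an $\eps$-perturbation satisfies
\begin{equation}\label{eq:gron}
 g^{-1}\beta^z(g)=e^{O_T(\eps)}e^z,\qquad D\beta^z=\Ad(e^{-z})+O_T(\eps),
 \qquad |z|\leq T,
\end{equation}
once $\eps$ is small in terms of $T$.

\item Let $L$ be the centralizer of $H_0$ and $Q=L\exp(\fu)$. We identify $\fn$ with
an open subset of the flag manifold $G/Q$ by $w\mapsto e^wQ$. Then $e^z\cdot w=z+w$,
$a\cdot w=\Lambda w$ and $l\cdot w=\Ad(l)w$ for $l\in L$. The vector field on $\fn$
induced by $V\in\fg$ is
\[
 V^\sharp(w)=(\Ad(e^{-w})V)_\fn=V_\fn+[V_\fl,w]+\tfrac12[w,[w,V_\fu]].
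\]

\item Let $\bL=\Ad(L)|_\fn$. This is a closed subgroup of $GL(\fn)$, being of finite
index in a real algebraic group, and it contains the positive scalars. We fix a
linear projection $S$ of $\mathfrak{gl}(\fn)$ with kernel
$\mathrm{Lie}(\bL)=\ad(\fl)|_\fn$.

\item Let $B$ be the closed unit ball of $\fn$. We fix an even smooth probability
density $\chi$ supported in the interior of $B$, and the exponent $r=2\dim M$. Thus
$r>\dim M\geq k$ and $r\geq4$.
\end{enumerate}

\subsection{Basic examples}
\begin{example}\label{ex:conf}
Let $G=SO(k+1,1)^\circ$. Then $\fn=\RR^k$, $G/Q$ is the $k$-sphere, and $\bL$ is the
group of orientation preserving linear similarities. The $V^\sharp$ are the
infinitesimal M\"obius transformations. Here $N$ is of projective type exactly when
$k\leq2$. The reader may keep this example in mind throughout.
\end{example}

\begin{example}
Let $G=SL(n,\RR)$ and let $\fn$ be an upper right block of size $m\times(n-m)$. Then
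$G/Q$ is a Grassmannian, and $N$ is of projective type exactly when $m=1$ or
$m=n-1$.
\end{example}

\subsection{Basic algebraic properties}
We use the following standard facts about the grading; see
\cite[Sections 3.1--3.2]{CS}.
\begin{enumerate}
\item[(A1)] We have $[\fn,\fu]=\fl$, and no nonzero element of $\fl$ or $\fu$
commutes with $\fn$. In particular $V\mapsto V^\sharp$ is injective.
\end{enumerate}
The next fact is the generalized Liouville theorem: $\fg$ is the full prolongation of
$\fn\oplus\fl$. See \cite{Oc} and \cite[Section 5]{Ya}.
\begin{enumerate}
\item[(A2)] If $N$ is not of projective type, then every polynomial map
$E:\fn\to\fn$ with $S\,dE=0$ is of the form $V^\sharp$, $V\in\fg$.
\end{enumerate}
From here to the end of Section \ref{se:proof}, $N$ is not of projective type.

If $\kappa\in G$ and both $w$ and $\kappa\cdot w$ lie in $\fn$, then the derivative
$D_w\kappa$ belongs to $\bL$. Indeed, $\kappa e^w=e^{\kappa\cdot w}le^Z$ with
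$l\in L$ and $Z\in\fu$, and $D_0e^Z$ is the identity. This has the following
consequence. Let $\theta,g\in G$ and $R>0$, and put
$\kappa(z)=\theta^{-1}\beta^{Rz}(g)$ and $F(z)=\kappa(z)\cdot0$. Wherever
$F(z)\in\fn$, the chain rule gives
\begin{equation}\label{eq:dF}
 dF(z)=R\,D_0\kappa(z)\,\big(1+p_\fn(\beta^{Rz}g)\big)
 \ \in\ \bL\cdot\big(1+p_\fn(\beta^{Rz}g)\big).
\end{equation}

\section{Preliminaries on almost conformal maps}
In this section all maps are defined on $B$, and $W^{-1,t}$ denotes the dual of
$W_0^{1,t/(t-1)}$.

\subsection{Korn's inequality}
For $E:B\to\fn$, let $\Pi E\in\fg$ be the element for which $(\Pi E)^\sharp$ is the
orthogonal projection of $E$ to $\fg^\sharp$ in $L^2(\chi\,dz)$. The map $\Pi$ is
integration against a smooth compactly supported kernel, and $\Pi V^\sharp=V$. Since
$\chi$ is even, $\Pi$ sends linear maps into $\fl$.

\begin{lemma}\label{le:korn}
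Let $m\in\{0,1\}$ and $t\in\{2,r\}$, and let $A\in GL(\fn)$ be close enough to the
identity. If $E\in W^{m,t}$ and $\Pi E=0$, then
\[
 \norm{E}_{W^{m,t}}\leq C\norm{S(dE\,A^{-1})}_{W^{m-1,t}}.
\]
\end{lemma}

\begin{proof}
It is enough to treat $A=1$, because the error $C|A-1|\,\norm{E}_{W^{m,t}}$ can be
absorbed. By (A2), a homogeneous cubic map $E$ is determined by $S\,dE$. Therefore
each third derivative of an arbitrary $E$ is a fixed linear combination of the
second derivatives of the entries of $S\,dE$. Ne\v cas' inequality \cite{Ne} states
that
\[
 \norm{u}_{W^{j,t}}\leq C_j(\norm{u}_{W^{j-1,t}}+\norm{du}_{W^{j-1,t}})
\]
for every integer $j$. Applying it three times, we obtain
\[
 \norm{E}_{W^{m,t}}\leq C\norm{S\,dE}_{W^{m-1,t}}+C\norm{E}_{W^{m-1,t}}.
\]
A distribution with $S\,dE=0$ has vanishing third derivatives, so it lies in
$\fg^\sharp$ by (A2). It is zero if also $\Pi E=0$. Since $W^{m,t}$ embeds compactly
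in $W^{m-1,t}$, the last term can be dropped on $\ker\Pi$.
\end{proof}

\subsection{Balanced maps}\label{se:bal}
We call a continuous map $F:B\to\fn$ \emph{balanced} if $\Pi(F-\id)=0$.

The map $(\gamma,F)\mapsto\Pi(\gamma\cdot F-\id)$ is smooth near $(1,\id)$ in
$G\times C^0(B,\fn)$. Its derivative in $\gamma$ at that point is the identity of
$\fg$. By the implicit function theorem, for each $F$ in a small $C^0$ ball around
$\id$ there is a unique $\gamma(F)$ in a fixed neighborhood of $1$ such that
\[
 \hat F:=\gamma(F)\cdot F
\]
is balanced, and $\gamma(F)$ is smooth in $F$. If $A$ is linear, the same argument
applies inside $L$. Hence $\gamma(A)\in L$ and $\hat A$ is linear.

On the same ball we define $\cP(F)\in\mathrm{Hom}(\fn,\fg)$ by
\begin{equation}\label{eq:P}
 \Pi\big((X+\cP(F)X)^\sharp\circ F\big)=\Pi(\partial_XF),\qquad X\in\fn.
\end{equation}
The right side makes sense for continuous $F$, by integration by parts. The map $\cP$
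is smooth and $\cP(\id)=0$. Differentiating the two defining equations in a direction
$\dot F$ gives
\begin{equation}\label{eq:lip}
 |D\gamma(F)\dot F|+|D\cP(F)\dot F|\leq C\norm{\dot F}_{L^2}.
\end{equation}
The ball is convex. So $\gamma$, $\cP$ and $F\mapsto\hat F$ are Lipschitz on it with
respect to the $L^2$ norm.

\begin{lemma}\label{le:nonlin}
There is $\delta>0$ with the following property. Let $F\in C^1(B,\fn)$,
$A\in GL(\fn)$ and $e\in C^0(B,\mathfrak{gl}(\fn))$. Suppose that
$\norm{F-\id}_{C^1}$, $|A-1|$ and $\norm{e}_\infty$ are at most $\delta$, and that
$dF(z)\in\bL\cdot(A+e(z))$ for all $z\in B$. Then
\begin{align}
 \norm{\hat F-\hat A}_{W^{1,r}}&\leq C\norm{e}_\infty,\label{eq:strong}\\
 \norm{\hat F-\hat A}_{L^2}&\leq C\big(\norm{e}_{W^{-1,2}}+\norm{e}_\infty^2\big).
 \label{eq:weak}
\end{align}
\end{lemma}

\begin{proof}
Write $\hat A=lA$ with $l\in\bL$. The hypotheses hold for $(\hat F,\hat A,le)$, with
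$C\delta$ in place of $\delta$. So we may assume that $F$ and $A$ are balanced. Then
$E=F-A$ satisfies $\Pi E=0$ and $|dE|\leq C\delta$.

Write $dF=\lambda(A+e)$, where $\lambda(z)\in\bL$. Then
$\lambda-1=(dE-e)(A+e)^{-1}$ is small. Since $\bL$ is closed,
$S(\lambda-1)=O(|\lambda-1|^2)$. It follows that
\[
 S(dE\,A^{-1})=S(eA^{-1})+O(|dE|^2+|e|^2).
\]
Lemma \ref{le:korn} with $(m,t)=(1,r)$ gives
$\norm{E}_{W^{1,r}}\leq C\norm{e}_\infty+C\delta\norm{dE}_{L^r}$. This proves
\eqref{eq:strong} when $\delta$ is small. With $(m,t)=(0,2)$ it gives
\[
 \norm{E}_{L^2}\leq C\big(\norm{e}_{W^{-1,2}}+\norm{dE}_{L^4}^2+\norm{e}_\infty^2\big).
\]
As $r\geq4$, \eqref{eq:weak} follows from \eqref{eq:strong}.
\end{proof}

We fix this $\delta$ for the rest of the paper.

\section{Linearization and frames}
Throughout this section $\beta$ is an $\eps$-perturbation of $\alpha$.

\subsection{Main result}
\begin{definition}
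Let $R\geq1$. A \emph{frame at scale $R$} is a $\Gamma$-equivariant $C^1$ map
$\Theta:G\to G$ with two properties. The induced map of $M$ is homotopic to the
identity, and for every $g\in G$ the map
\[
 F_g(z)=\Theta(g)^{-1}\beta^{Rz}(g)\cdot0,\qquad z\in B,
\]
takes values in $\fn$, is balanced, and satisfies $\norm{F_g-\id}_{C^1}\leq\delta$.
\end{definition}

\begin{proposition}\label{pr:frame}
Let $\Theta$ be a frame at scale $R$. Then:
\begin{enumerate}
\item\label{it:F} $\norm{F_g-\id}_{C^0}+\norm{F_g-\id}_{W^{1,2}}\leq C\eps$;
\item\label{it:var} $\Theta$ is a diffeomorphism, and the derivative of
$g\mapsto F_g$ along $\xi\in T_gG$ satisfies
$\norm{\partial_\xi F_g}_{L^2}\leq C\eps\,|D\Theta(\xi)|$;
\item\label{it:ren} $z\mapsto\Theta\circ\beta^{Rz}\circ\Theta^{-1}$ is a
$C\eps$-perturbation of $\alpha$, with generators $X+p'X$ where
$p'(\Theta(g))=\cP(F_g)$.
\end{enumerate}
\emph{Note.} Neither the constants nor the required smallness of $\eps$ depend on $R$.
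\end{proposition}

\subsection{The linearized equation along an orbit}
For $\xi\in T_gG$ we write
\begin{equation}\label{eq:dec}
 D\beta^z(\xi)=(1+p)Y(z)+J(z),\qquad Y(z)\in\fn,\quad J(z)\in\fq,
\end{equation}
where $p$ is evaluated at $\beta^z(g)$. Put $Y_R(z)=R^{-1}Y(Rz)$. If $\beta=\alpha$
then $Y=\xi^\sharp$. In general $Y$ stays close to $\fg^\sharp$ at every scale.

\begin{lemma}\label{le:jac}
Let $R\geq1$ and $W=\Pi Y_R$. Then
$\norm{Y_R-W^\sharp}_{W^{1,2}(B)}\leq C\eps|W|$. Moreover, $W\neq0$ if $\xi\neq0$.
\end{lemma}

\begin{proof}
The function $\mathcal J(z)=D\beta^z(\xi)\in\fg$ is $C^1$ and solves the variational
equation
\[
 \partial_X\mathcal J+[(1+p)X,\mathcal J]=dp(\mathcal J)X,\qquad X\in\fn.
\]
Because the flows commute, $(1+p)Y_0$ solves the same equation for every constant
$Y_0\in\fn$. Substituting \eqref{eq:dec}, we get
\[
 (1+p)\partial_XY+\partial_XJ+[(1+p)X,J]=dp(J)X .
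\]
The $\fn$-component shows that $|dY|\leq C|J|$. So for unit vectors $X$ the three
components read
\begin{equation}\label{eq:three}
\begin{aligned}
 \partial_XY&=[J_\fl,X]+O(\eps|J|),\\
 \partial_XJ_\fl&=[J_\fu,X]+O(\eps|J|),\\
 \partial_XJ_\fu&=O(\eps|J|).
\end{aligned}
\end{equation}
It is essential that the errors do not involve $Y$.

Fix $z_0\in\fn$. For $|z-z_0|\leq3$ the last two equations give
$|J(z)|\leq C|J(z_0)|$ and
\[
 J_\fl(z)=J_\fl(z_0)+[J_\fu(z_0),z-z_0]+O(\eps|J(z_0)|).
\]
By (A1) it follows that
\[
 \norm{J}_{L^2(z_0+3B)}\leq C|J(z_0)|\leq C\norm{J_\fl}_{L^2(z_0+B)}.
\]
Let $z_0$ run through a maximal $2$-separated subset of $(R-1)B$. The balls $z_0+B$
lie in $RB$ and have disjoint interiors, and the balls $z_0+3B$ cover $RB$. Hence,
with all norms taken in $L^2(RB)$,
\[
 \norm{J}\leq C\norm{J_\fl}\overset{(1)}{\leq}C\norm{dY}+C\eps\norm{J}.
\]
In $(1)$ we used (A1) and the first equation of \eqref{eq:three}. Thus
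$\norm{J}\leq C\norm{dY}$, and the same equation gives
$\norm{S\,dY}\leq C\eps\norm{dY}$. We rescale to $B$ and apply Lemma \ref{le:korn}:
\[
 \norm{Y_R-W^\sharp}_{W^{1,2}}\leq C\eps\norm{dY_R}_{L^2}
 \leq C\eps|W|+C\eps\norm{Y_R-W^\sharp}_{W^{1,2}}.
\]
This proves the estimate. If $W=0$, then $Y$ vanishes on $RB$, hence so does $J$, and
$\xi=0$.
\end{proof}

\subsection{Proof of Proposition \ref{pr:frame}}
\eqref{it:F}: By \eqref{eq:dF}, Lemma \ref{le:nonlin} applies to $F_g$ with $A=1$ and
$e(z)=p_\fn(\beta^{Rz}g)$. Now use \eqref{eq:strong} and $r>k$.

\smallskip
\eqref{it:var}: Write $F=F_g$, $V=D\Theta(\xi)$ and $W=\Pi Y_R$. The term $J\in\fq$
in \eqref{eq:dec} does not move the point of $G/Q$. So by \eqref{eq:dF},
\begin{equation}\label{eq:var}
 \partial_\xi F=dF\,Y_R-V^\sharp\circ F .
\end{equation}
By \eqref{it:F} and Lemma \ref{le:jac}, the map
\[
 dF\,Y_R-W^\sharp\circ F=dF\,(Y_R-W^\sharp)+(dF\,W^\sharp-W^\sharp\circ F)
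\]
has $L^2$ norm at most $C\eps|W|$. Hence
$\partial_\xi F=(W-V)^\sharp\circ F+O(\eps|W|)$ in $L^2$. Every $F_g$ is balanced, so
$\Pi(\partial_\xi F)=0$. The linear map $U\mapsto\Pi(U^\sharp\circ F)$ is close to
the identity, and therefore $|W-V|\leq C\eps|W|$. This gives
$\norm{\partial_\xi F}_{L^2}\leq C\eps|V|$.

It also shows that $V\neq0$ when $\xi\neq0$. So $\Theta$ induces a covering of $M$.
This covering has degree one and is thus a diffeomorphism. By equivariance $\Theta$
is a diffeomorphism of $G$.

\smallskip
\eqref{it:ren}: Take $\xi=R\tilde X(g)$. Then $Y_R=X$. Applying $\Pi$ to
\eqref{eq:var} and comparing with \eqref{eq:P}, we find $V=X+\cP(F_g)X$. The map
$g\mapsto F_g\in C^0(B,\fn)$ is $C^1$, so $p'$ is $C^1$. The bound
$\norm{p'}_{C^1}\leq C\eps$ follows from \eqref{eq:lip}, \eqref{it:F} and
\eqref{it:var}. \qed

\section{Averaging operators}

\subsection{Notations and main result}
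Let $\Lambda\geq2$, and let $\beta$ be an $\eps$-perturbation of $\alpha$. For a
function $f$ on $M$ and $\phi\in C_c^\infty(\fn)$, put
\[
 f_z=f\circ\beta^{\Lambda z},\qquad \cA_\phi f=\int\phi(z)f_z\,dz,\qquad
 \cT_\beta f(y)=(\cA_\chi f)(ya^{-1}).
\]

\begin{proposition}\label{pr:avg}
There is a constant $C$ with the following property. For every $\eta>0$ there are
$\Lambda\geq2$ and $\eps_1>0$ such that, for all $\eps_1$-perturbations $\beta$ and
all $f\in C^1(M)$,
\[
 \norm{d\,\cT_\beta f}_\infty\leq C\norm{df}_\infty,\qquad
 \norm{d\,\cT_\beta f}_2\leq\eta\norm{df}_2 .
\]
\end{proposition}

\subsection{Proof of Proposition \ref{pr:avg}}
The operator $\cT_\beta$ preserves constants, so we assume that $f$ has mean zero.

\smallskip
\textbf{\emph{Step 1}: A commutation formula and the uniform bound.}
For $V\in\fg$ we have
\[
 V(\cT_\beta f)(y)=\big((\Ad(a)V)\cA_\chi f\big)(ya^{-1}).
\]
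Put $V^\flat(z)=V_\fl-[z,V_\fu]\in\fl$. Then
\[
 \Ad(e^{-\Lambda z})\Ad(a)V=\Ad(a)\Ad(e^{-z})V
 =\Lambda V^\sharp(z)+V^\flat(z)+\Lambda^{-1}V_\fu .
\]
The derivative of $f_z$ in the variable $z$ along $X\in\fn$ is
$\Lambda(\tilde Xf)_z$. So \eqref{eq:gron} and an integration by parts in $z$ give
\begin{equation}\label{eq:comm}
 (\Ad(a)V)\cA_\phi f=-\cA_{\dv(\phi V^\sharp)}f
 +\int\phi(z)\,(V^\flat(z)f)_z\,dz+\mathcal R,
\end{equation}
where
\[
 |\mathcal R|\leq(\Lambda^{-1}+C_{\Lambda,\phi}\,\eps)\,|V|\int|\phi(z)|\,|df|_z\,dz .
\]
Since $\norm{f}_\infty\leq C\norm{df}_\infty$, the first estimate of the proposition
follows as soon as $C_{\Lambda,\chi}\,\eps\leq1$. Its constant is independent of
$\Lambda$.

\smallskip
Suppose that the second estimate fails for some $\eta$. Then there are
$\Lambda_i\to\infty$, $\eps_i$-perturbations $\beta_{(i)}$, and functions $f^i$ of
mean zero such that
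\[
 \norm{df^i}_2=1,\qquad \norm{d\,\cT_{\beta_{(i)}}f^i}_2>\eta .
\]
Here $\eps_i$ may be taken as small as we like after $\Lambda_i$ is chosen. So we may
assume that the errors in \eqref{eq:gron} for $T=i\Lambda_i$ tend to zero, and that
$C_{\Lambda_i,\phi}\,\eps_i\to0$ for every $\phi$. In particular the Jacobian of
$\beta_{(i)}^{\Lambda_iz}$ tends to $1$, locally uniformly in $z$, and
$\norm{\mathcal R}_2\to0$ in \eqref{eq:comm}. Below, $\cA_\phi$ and the subscript $z$
refer to $\beta_{(i)}$ and $\Lambda_i$. We pass to subsequences freely.

\smallskip
\textbf{\emph{Step 2}: $\norm{\cA_\phi f^i}_2\to0$ for every $\phi$.}
By the Poincar\'e inequality and Rellich's theorem, we may assume that $f^i$
converges in $L^2$. The operators $\cA_\phi$ are uniformly bounded on $L^2$, so it
suffices to consider one fixed smooth function of mean zero. For such a function we
may replace $\beta_{(i)}$ by $\alpha$, at the cost of an error $o(1)$. The action
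$\alpha$ is ergodic by Moore's theorem \cite{Mo}, and the claim follows from the mean
ergodic theorem.

\smallskip
\textbf{\emph{Step 3}: $\norm{\cA_\phi(Hf^i)}_2\to0$ for every $\phi$ and every
$H\in\fl$.}
Define sesquilinear forms on the complexification of $\fl$ by
\[
 c_i(z)(H',H)=\langle(H'f^i)_z,\,Hf^i\rangle .
\]
We may assume that $c_i$ converges weak-$*$ in $L^\infty$, on every compact subset of
$\fn$, to a function $c$ that is bounded on $\fn$. Since the Jacobians tend to $1$,
\begin{equation}\label{eq:pos}
 \lim_i\norm{\cA_\phi(Hf^i)}_2^2
 =\iint\phi(z)\overline{\phi(z')}\,c(z-z')(H,H)\,dz\,dz'.
\end{equation}
Thus $c(\cdot)(H,H)$ is a bounded function of positive type. Such a function agrees
almost everywhere with a continuous one, whose modulus is largest at $0$
\cite[Section 3.3]{Fo}. By polarization we may assume that $c$ is continuous.

Now let $H\in\fl$ and $Z\in\fu$, and put $u^i=\cA_\phi f^i$. By \eqref{eq:comm} with
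$V=H$ and with $V=Z$, and by Step 2,
\[
 \norm{Hu^i}_2=O_\phi(1),\qquad
 \Lambda_i^{-1}Zu^i=-\int\phi(z)\,([z,Z]f^i)_z\,dz+o(1)\quad\text{in }L^2 .
\]
The fields $H$ and $Z$ preserve the Haar measure. Hence
\[
 \langle Zu,Hf\rangle=\langle Hu,Zf\rangle-\langle u,[Z,H]f\rangle
\]
for smooth $u$ and $f$, and by approximation for $u,f\in C^1(M)$. For $u=u^i$ and
$f=f^i$ the right side stays bounded. Dividing by $\Lambda_i$ and passing to the
limit, we obtain
\[
 \int\phi(z)\,c(z)([z,Z],H)\,dz=0 .
\]
As $\phi$ is arbitrary, $c(z)([z,Z],H)=0$ for all $z$. Put $z=tX$, divide by $t$ and
let $t\to0$. This gives $c(0)([X,Z],H)=0$ for all $X\in\fn$. Since $[\fn,\fu]=\fl$,
we conclude that $c(0)=0$. So $c(z)(H,H)=0$ for all $z$, and the claim follows from
\eqref{eq:pos}.

\smallskip
\textbf{\emph{Step 4}: Conclusion.}
The vector $V^\flat(z)$ lies in $\fl$ and is affine in $z$. By Steps 2 and 3, every
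term on the right of \eqref{eq:comm} tends to zero in $L^2$. Right translation by $a$
preserves the measure, so $\norm{d\,\cT_{\beta_{(i)}}f^i}_2\to0$. This is a
contradiction. \qed

\subsection{Equidistribution}
Let $\mu_s$ be the law of $\Lambda z_1+\dots+\Lambda^sz_s$, where the $z_j$ are
independent with density $\chi$. It is supported in $2\Lambda^sB$. We write $\osc$
for the diameter of the range of a function.

\begin{corollary}\label{co:equi}
There are $\Lambda\geq2$ and $\eps_1>0$ with the following property. Let
$\beta_0,\dots,\beta_s$ be $\eps_1$-perturbations of $\alpha$. Let
$\tau_1,\dots,\tau_s$ be $C^1$ diffeomorphisms of $M$ with
$\norm{D\tau_j^{\pm1}}\leq2$, such that the maps $T_j(x)=\tau_j(xa)$ satisfy
$T_j\circ\beta_{j-1}^{\Lambda z}=\beta_j^z\circ T_j$. Then for all $f\in C^1(M)$,
\[
 \osc\Big(\int f\circ\beta_0^z\,d\mu_s(z)\Big)\leq C2^{-s}\norm{df}_\infty .
\]
\end{corollary}

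\begin{proof}
Put $u_0=f$ and $u_j=(\cT_{\beta_{j-1}}u_{j-1})\circ\tau_j^{-1}$. By induction,
\[
 u_s\circ T_s\circ\dots\circ T_1=\int f\circ\beta_0^z\,d\mu_s(z).
\]
Proposition \ref{pr:avg} gives $\norm{du_s}_2\leq(C\eta)^s\norm{df}_\infty$ and
$\norm{du_s}_\infty\leq C^s\norm{df}_\infty$, where $C$ does not depend on $\eta$. By
H\"older's inequality, $\norm{du_s}_r\leq(C\eta^{2/r})^s\norm{df}_\infty$. Choose
$\eta$ with $C\eta^{2/r}\leq\frac12$. Since $r>\dim M$, Morrey's inequality gives
$\osc u_s\leq C\norm{du_s}_r$, and the result follows.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{se:proof}
We fix $\Lambda$ as in Corollary \ref{co:equi}. From now on constants may depend on
$\Lambda$. Put $\rho=2^{-1/12}$, so that $\Lambda^{-1}<\rho<1$.

\subsection{Setting up the iteration}
For $z\in B$ we define inductively
\begin{gather*}
 \Phi_{g,0}(z)=g^{-1}\beta^z(g)\cdot0,\qquad
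 \Phi_{g,j}(z)=a^{-1}\Theta_{j-1}(g)^{-1}\beta^{\Lambda^jz}(g)\cdot0\quad(j\geq1),\\
 \vartheta_j(g)=\gamma(\Phi_{g,j})^{-1},\qquad
 \Theta_j(g)=g\,\vartheta_0(g)\,a\,\vartheta_1(g)\cdots a\,\vartheta_j(g).
\end{gather*}
The definition makes sense as long as $\Phi_{g,j}$ is $C^0$ close to the identity. In
that case $\vartheta_j$ is a $\Gamma$-invariant $C^1$ function with values near $1$.
So $\Theta_j$ is equivariant, and it induces a map homotopic to the identity. The map
\[
 F_{g,j}(z)=\Theta_j(g)^{-1}\beta^{\Lambda^jz}(g)\cdot0=\hat\Phi_{g,j}(z)
\]
is balanced. Put $\norm{\vartheta_j}=\sup_gd(\vartheta_j(g),1)$.

\begin{proposition}\label{pr:iter}
If $\eps$ is small enough, then for every $j\geq0$ the map $\Theta_j$ is defined and
is a frame at scale $\Lambda^j$, and
\[
 \norm{\vartheta_j}\leq C\min(\eps,\rho^j).
\]
Moreover, $\vartheta_j\circ\Theta_j^{-1}$ is $C\eps$-Lipschitz for $j\geq1$.
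\end{proposition}

\subsection{Convergence}
We prove by induction on $n$ the statement
\[
 (I_n):\quad \Theta_0,\dots,\Theta_n\text{ are frames at scales }1,\dots,\Lambda^n,
 \text{ and }\sum_{j\leq n}\norm{\vartheta_j}\leq\sqrt\eps .
\]
The estimates of Proposition \ref{pr:iter} are obtained along the way, and no
constant depends on $n$. By \eqref{eq:gron} and \eqref{eq:dF} we have
$\norm{\Phi_{g,0}-\id}_{C^1}\leq C\eps$. So $\norm{\vartheta_0}\leq C\eps$, and
$(I_0)$ holds.

Assume $(I_n)$. By Proposition \ref{pr:frame}, for $j\leq n$ the action
$\beta_j^z=\Theta_j\circ\beta^{\Lambda^jz}\circ\Theta_j^{-1}$ is a
$C\eps$-perturbation of $\alpha$. Its generators are $X+p_jX$, where
$p_j(\Theta_j(g))=\cP(F_{g,j})$. Put
\[
 d_j=\inf_A\ \sup_g\norm{F_{g,j}-A}_{L^2},
\]
where $A$ runs over the balanced linear maps. Taking $A=\id$ shows that
$d_j\leq C\eps$. So only maps $A$ close to the identity are relevant, and
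\eqref{eq:lip} gives
\begin{equation}\label{eq:osc}
 \osc p_j\leq Cd_j .
\end{equation}

\smallskip
\textbf{\emph{Step 1}: The transition maps.}
Let $1\leq j\leq n$. From $\Theta_j=\Theta_{j-1}a\vartheta_j$ we get
\[
 F_{g,j-1}(z)=\big(a\vartheta_j(g)a^{-1}\big)\cdot\big(\Lambda F_{g,j}(z/\Lambda)\big).
\]
The left side is balanced, and $a\vartheta_j(g)a^{-1}$ is close to $1$. By the
uniqueness in Section \ref{se:bal},
\[
 a\vartheta_j(g)a^{-1}=\gamma\big(\Lambda F_{g,j}(\cdot/\Lambda)\big).
\]
A balanced linear map $A$ is unchanged by this rescaling, and $\gamma(A)=1$. So
\eqref{eq:lip} and Proposition \ref{pr:frame}\eqref{it:var} give
\begin{equation}\label{eq:theta}
 \norm{\vartheta_j}\leq Cd_j,\qquad
 \norm{D(\vartheta_j\circ\Theta_j^{-1})}\leq C\eps .
\end{equation}
Therefore $T_j=\Theta_j\circ\Theta_{j-1}^{-1}$ has the form $T_j(x)=\tau_j(xa)$, where
\[
 \tau_j^{-1}(y)=y\,\vartheta_j(\Theta_j^{-1}y)^{-1},\qquad D\tau_j^{\pm1}=1+O(\eps).
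\]
So Corollary \ref{co:equi} applies to every string $\beta_i,\dots,\beta_{i+s}$ with
$i+s\leq n$.

\smallskip
\textbf{\emph{Step 2}: Distortion.}
The element $\vartheta_j^{-1}a^{-1}$ maps $B$ into itself. Its derivative on $B$ is
$\Lambda^{-1}(1+O(\norm{\vartheta_j}))$, and it moves $0$ by $O(\norm{\vartheta_j})$.
For $0\leq i\leq m\leq n$, put
\[
 \sigma(g)=\Theta_m(g)^{-1}\Theta_i(g)
 =\vartheta_m^{-1}a^{-1}\cdots\vartheta_{i+1}^{-1}a^{-1}.
\]
By $(I_n)$ and the chain rule,
\begin{equation}\label{eq:dist}
 \sigma\cdot B\subset B,\qquad |\sigma\cdot0|\leq C\sqrt\eps,\qquad
 D_w\sigma=\Lambda^{i-m}(1+O(\sqrt\eps))\quad(w\in B).
\end{equation}
Taking $i=0$ and composing with $\vartheta_0^{-1}$, we also get
\begin{equation}\label{eq:dist0}
 D_0\big(\Theta_m(g)^{-1}g\big)=\Lambda^{-m}(1+O(\sqrt\eps)).
\end{equation}

\smallskip
\textbf{\emph{Step 3}: A recursive inequality.}
We claim that for $s\geq1$, $i\geq0$ and $m=i+2s\leq n$,
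\begin{equation}\label{eq:rec}
 d_m\leq C_1(2^{-s}+d_i^2).
\end{equation}
Fix $g$. For $z\in B$ write $g'=\beta^{\Lambda^mz}(g)$, and put
\[
 \kappa(z)=\Theta_m(g)^{-1}\Theta_i(g')
 =\Theta_m(g)^{-1}\beta_i^{\Lambda^{2s}z}(\Theta_i(g)),\qquad
 F(z)=\kappa(z)\cdot0 .
\]
By \eqref{eq:gron} for $\beta_m$, we have $\kappa(z)=e^{O(\eps)}e^z\sigma(g')$. So
\eqref{eq:dist} gives
\[
 F(z)=z+O(\sqrt\eps),\qquad
 D_w\kappa(z)=\Lambda^{-2s}(1+O(\sqrt\eps))\quad(w\in B).
\]
By \eqref{eq:dF} for $\beta_i$, it follows that $\norm{F-\id}_{C^1}\leq C\sqrt\eps$.
Also $F_{g,m}(z)=\kappa(z)\cdot F_{g',i}(0)$, so $|F_{g,m}-F|\leq C\Lambda^{-2s}$.
Since $F_{g,m}$ is balanced,
\begin{equation}\label{eq:near}
 \norm{F_{g,m}-\hat F}_{L^2}\leq C\Lambda^{-2s}.
\end{equation}

Let $f=(p_i)_\fn$, and let $b$ be one of the values of the function
$\int f\circ\beta_i^z\,d\mu_s(z)$. We choose $b$ independently of $g$. Put $A=1+b$
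and
\[
 e(z)=f\big(\beta_i^{\Lambda^{2s}z}(\Theta_i(g))\big)-b,\qquad z\in\fn .
\]
Then $|b|\leq C\eps$, and $\norm{e}_\infty\leq Cd_i$ by \eqref{eq:osc}. By
\eqref{eq:dF}, $dF\in\bL\cdot(A+e)$ on $B$.

Let $\mu$ be the image of $\mu_s$ under multiplication by $\Lambda^{-2s}$. It is
supported in $2\Lambda^{-s}B$. Put $\bar e=\int e(\cdot+w)\,d\mu(w)$. Then
\[
 \norm{e}_{W^{-1,2}(B)}\leq\norm{e-\bar e}_{W^{-1,2}(B)}+C\norm{\bar e}_\infty
 \overset{(1)}{\leq}C\Lambda^{-s}+C2^{-s}.
\]
In $(1)$ we used the bound
$\norm{e-e(\cdot+w)}_{W^{-1,2}(B)}\leq C|w|\,\norm{e}_\infty$ for the first term, and
Corollary \ref{co:equi} for the second. Now \eqref{eq:weak} gives
\[
 \norm{\hat F-\hat A}_{L^2}\leq C(2^{-s}+d_i^2).
\]
The balanced linear map $\hat A$ does not depend on $g$. Together with
\eqref{eq:near}, this proves \eqref{eq:rec}.

\smallskip
\textbf{\emph{Step 4}: Exponential decay.}
Let $c_0=1/(2C_1)$, and choose $m_0\geq6$ with $2C_1\rho^{m_0}\leq c_0/2$. We show by
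induction that $d_m\leq c_0\rho^m$ for all $m\leq n$. For $m\leq m_0$ this follows
from $d_m\leq C\eps$, if $\eps$ is small. For $m>m_0$ take $s=\lfloor m/6\rfloor$ and
$i=m-2s$. Then $2m/3\leq i<m$ and $2^{-s}\leq2\rho^{2m}$. So \eqref{eq:rec} gives
\[
 d_m\leq2C_1\rho^{2m}+C_1c_0^2\rho^{4m/3}\leq c_0\rho^m .
\]
By \eqref{eq:theta}, $\norm{\vartheta_j}\leq C\min(\eps,\rho^j)$ for $j\leq n$. Hence
\begin{equation}\label{eq:sum}
 \sum_{j\leq n}\norm{\vartheta_j}\leq C\eps\log(1/\eps).
\end{equation}

\smallskip
\textbf{\emph{Step 5}: The next frame.}
For $z\in B$ write $g'=\beta^{\Lambda^{n+1}z}(g)$. Then
\[
 \Phi_{g,n+1}(z)=a^{-1}\big(\Theta_n(g)^{-1}\Theta_n(g')\big)
 \big(\Theta_n(g')^{-1}g'\big)\cdot0 .
\]
By \eqref{eq:gron} for $\beta_n$, the first bracket equals
$e^{O(\eps)}e^{\Lambda z}$. The second bracket sends $0$ to $F_{g',n}(0)$, which is
$O(\eps)$ by Proposition \ref{pr:frame}\eqref{it:F}. Its derivative at $0$ is given
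by \eqref{eq:dist0}. With \eqref{eq:dF} we obtain
\[
 \Phi_{g,n+1}(z)=z+O(\eps),\qquad d\Phi_{g,n+1}(z)=1+O(\sqrt\eps).
\]
So $\vartheta_{n+1}$ is defined, $\norm{\vartheta_{n+1}}\leq C\eps$, and
$\norm{F_{g,n+1}-\id}_{C^1}\leq C\sqrt\eps\leq\delta$. Thus $\Theta_{n+1}$ is a
frame. By \eqref{eq:sum},
\[
 \sum_{j\leq n+1}\norm{\vartheta_j}\leq C\eps\log(1/\eps)+C\eps\leq\sqrt\eps .
\]
This proves $(I_{n+1})$, and with it Proposition \ref{pr:iter}. \qed

\subsection{The orbit equivalence}\label{se:h}\

\smallskip
\textbf{\emph{Step 1}: Definition of $h$.}
Every element near $1$ is uniquely a product $qe^w$ with $q\in Q$ and $w\in\fn$, both
small. Starting from $w_{-1}=0$, define $q_j=q_j(g)$ and $w_j=w_j(g)$ by
\[
 e^{w_{j-1}/\Lambda}\,\vartheta_j(g)=q_je^{w_j}.
\]
Then $d(q_j,1)\leq C\norm{\vartheta_j}$ and
$|w_j|\leq\Lambda^{-1}|w_{j-1}|+C\norm{\vartheta_j}$. So
$|w_j|\leq C\min(\eps,\rho^j)$. Since $e^wa=ae^{w/\Lambda}$,
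\[
 \Theta_j(g)=g\,q_0\,a\,q_1\cdots a\,q_j\,e^{w_j}.
\]
The map $\Ad(a)$ does not expand $\fq$. Therefore the products
\[
 b_j=q_j\,(aq_{j+1}a^{-1})\,(a^2q_{j+2}a^{-2})\cdots\in Q
\]
converge uniformly in $g$, and $d(b_j,1)\leq C\sum_{i\geq j}\norm{\vartheta_i}$. We
define
\[
 h(g)=g\,b_0(g).
\]
This map is continuous and $\Gamma$-equivariant, and
$d(h(g),g)\leq C\eps\log(1/\eps)$. The induced map of $M$ is homotopic to the
identity, so it is surjective. Hence $h:G\to G$ is surjective. Finally,
$h(g)a^j=\Theta_j(g)\,e^{-w_j}\,ab_{j+1}a^{-1}$, so
\begin{equation}\label{eq:shadow}
 d\big(h(g)a^j,\Theta_j(g)\big)\leq C\rho^j .
\end{equation}

\smallskip
\textbf{\emph{Step 2}: $h$ maps each orbit of $\beta$ into a coset of $N$.}
Let $g'=\beta^z(g)$. Then $\Theta_j(g')=\beta_j^{z/\Lambda^j}(\Theta_j(g))$, so
$d(\Theta_j(g),\Theta_j(g'))\to0$. By \eqref{eq:shadow}, the element
$x=h(g)^{-1}h(g')$ satisfies $a^{-j}xa^j\to1$. This forces $x\in N$.

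\smallskip
\textbf{\emph{Step 3}: Distinct orbits go to distinct cosets.}
Suppose that $h(g')\in h(g)N$. Then $d(h(g)a^j,h(g')a^j)=O(\Lambda^{-j})$. By
\eqref{eq:shadow}, for large $j$ we can write
\[
 \Theta_j(g')=\Theta_j(g)e^{V_j},\qquad |V_j|=O(\rho^j).
\]
In this step the constants in these two decay estimates may depend on $g$ and $g'$.

Fix a large $j_0$. The orbits of $\beta_{j_0}$ are uniformly transverse to the cosets
of $Q$. So there is $z$ with $|z|\leq C|V_{j_0}|$ such that, after replacing $g'$ by
$\beta^{\Lambda^{j_0}z}(g')$, we have $V_{j_0}\in\fq$. For $j\geq j_0$ this
replacement moves $\Theta_j(g')$ by at most $C\Lambda^{j_0-j}|z|$. Hence we still have
$|V_j|=O(\rho^j)$, and all $V_j$ with $j\geq j_0$ are small.

We have
\[
 e^{V_{j+1}}=\vartheta_{j+1}(g)^{-1}\,a^{-1}e^{V_j}a\,\vartheta_{j+1}(g').
\]
By Proposition \ref{pr:iter}, $\norm{\vartheta_{j+1}}\leq C\eps$ and
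$d(\vartheta_{j+1}(g),\vartheta_{j+1}(g'))\leq C\eps|V_{j+1}|$. It follows that
\[
 |V_{j+1}-\Ad(a^{-1})V_j|\leq C\eps|V_j| ,
\]
with $C$ independent of $g$ and $g'$. The map $\Ad(a^{-1})$ contracts $\fn$ by
$\Lambda^{-1}$ and does not contract $\fq$. So $V_j$ stays in the cone
$\{|V_\fn|\leq|V_\fq|\}$ for all $j\geq j_0$, and
\[
 |V_j|\geq(1-C\eps)^{j-j_0}|V_{j_0}| .
\]
For small $\eps$ we have $1-C\eps>\rho$. Comparing with $|V_j|=O(\rho^j)$ gives
$V_{j_0}=0$. Since $\Theta_{j_0}$ is injective, the new point $g'$ equals $g$. So the
original $g'$ lies on the orbit of $g$.

\smallskip
\textbf{\emph{Step 4}: $h$ is injective on each orbit.}
Suppose that $h(\beta^z(g))=h(g)$. Since $b_0$ takes values in $Q$, we have
$\beta^z(g)Q=gQ$. Choose $j$ with $|z|\leq\Lambda^j$. Then
$F_{g,j}(z/\Lambda^j)=F_{g,j}(0)$. The map $F_{g,j}$ is $C^1$ close to the identity
on the convex set $B$, so it is injective. Thus $z=0$.

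\smallskip
By Steps 1--4, $h$ is a continuous equivariant bijection of $G$ that maps the orbits
of $\beta$ onto the cosets of $N$. It induces a continuous bijection of the compact
manifold $M$, which is the required orbit equivalence. Theorem \ref{th:main} is
proved. \qed

\section{Proof of Theorem \ref{th:class} and of the corollaries}

\subsection{Proof of Theorem \ref{th:class}}
One direction is Theorem \ref{th:main}. For the other, let $N$ be of projective type.
After an automorphism of $\fg=\mathfrak{sl}(m+1,\KK)$, we may assume that $\fn$ is
spanned over $\KK$ by the elementary matrices $e_{i0}$, $1\leq i\leq m$. Let
$\mathfrak d$ be the diagonal Cartan subalgebra and $X_0=\sum_ie_{i0}$. The map
$D\mapsto[D,X_0]$ is an isomorphism from $\mathfrak d$ onto $\fn$. Let
$X\mapsto D_X$ be its inverse. Since $\fn$ is abelian,
\[
 \Ad(e^{-X_0/t})(tD_X)=X+tD_X,\qquad t\neq0 .
\]
So the fields $X+tD_X$ commute. They generate an action that tends to $\alpha$ as
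$t\to0$, and its orbits are those of the identity component of a Cartan subgroup.

By a theorem of Prasad and Raghunathan \cite{PR}, every Cartan subgroup of $G$ has a
conjugate that meets $\Gamma$ in a cocompact subgroup. Hence the perturbed action has
a compact orbit. The action $\alpha$ is minimal and has none. So the two actions are
not orbit equivalent. \qed

\subsection{Proof of Corollary \ref{co:dyn}}
Minimality is preserved by orbit equivalence. To prove freeness, suppose that
$\beta^z(g)=\gamma g$ with $\gamma\in\Gamma$. Then $\gamma h(g)\in h(g)N$. As
$\alpha$ is free, $\gamma=1$. Step 4 of Section \ref{se:h} now gives $z=0$.

Corollary \ref{co:equi} applies to $\beta_0,\dots,\beta_s$ for every $s$. If
$f\in C^1(M)$, then the integral of $f$ against any $\beta_0$-invariant probability
measure lies in the range of $\int f\circ\beta_0^z\,d\mu_s(z)$. The diameter of this
range tends to zero. So $\beta_0$ is uniquely ergodic, and so is the conjugate action
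$\beta$.

Finally, $\Theta_j=T_j\circ\dots\circ T_1\circ\Theta_0$ and
$\norm{DT_i^{\pm1}}\leq2\Lambda\leq\Lambda^2$. If $\Lambda^{j-1}<|z|\leq\Lambda^j$,
the identity $\beta^z=\Theta_j^{-1}\circ\beta_j^{z/\Lambda^j}\circ\Theta_j$ gives
$\norm{D\beta^z}=O(\Lambda^{4j})=O(|z|^4)$. Hence all Lyapunov exponents vanish. The
topological entropy vanishes as well, since it is at most $\dim M$ times the
exponential growth rate of the derivative. \qed

\subsection{Proof of Corollary \ref{co:k}}
The oriented frame bundle is $\Gamma\backslash SO(k+1,1)^\circ$ for a cocompact
lattice $\Gamma$. By Example \ref{ex:conf}, $N\cong\RR^k$ is not of projective type
when $k\geq3$. All actions in the open set $\{\norm{p}_{C^1}<\eps_0\}$ are orbit
equivalent to $\alpha$, and hence to each other. So each of them is structurally
stable. The remaining properties follow from Corollary \ref{co:dyn}. \qed

\end{document}
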